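\documentclass[reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rmap}{\longrightarrow}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Cas}{Cas}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Frac}{Frac}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Gelfand--Kirillov problem for doubles and duals]
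{The Gelfand--Kirillov problem for Drinfeld doubles and dual Poisson groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a complex simple group of type $B_n$ ($n\geq 3$), $D_n$ ($n\geq 4$),
$E_6$, $E_7$, $E_8$ or $F_4$, equipped with any Poisson structure in the
Belavin--Drinfeld class. We prove that the Drinfeld double and the dual Poisson
group of $G$ have no log-canonical birational coordinates. Hence the Poisson
Gelfand--Kirillov problem has a negative answer for these groups, and they carry
no compatible cluster structure, ordinary or generalized. By specializing to
roots of unity we deduce that, in the same types, the quantum Gelfand--Kirillov
conjecture fails for the simply connected quantized enveloping algebra
$U_q(\fg)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Functions $x_1,\dots,x_n$ on a Poisson variety $Y$ are called
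\textbf{log-canonical} if
$$\{x_i,x_j\}=c_{ij}\,x_ix_j$$
for some constants $c_{ij}$. The quadratic \textbf{Poisson Gelfand--Kirillov
problem}, formulated by Goodearl and Launois \cite{GL}, asks whether the function
field of a given Poisson variety is freely generated by such functions over a
field of Casimirs. It is the semiclassical form of the \textbf{quantum
Gelfand--Kirillov conjecture}, which predicts that the division ring of fractions
of a quantum group is that of a quantum torus
$$x_ix_j=q^{a_{ij}}x_jx_i,\qquad a_{ij}\in\Z.$$
See \cite{AD,BG,FH}.

This paper treats both questions for the groups attached by Drinfeld to a simple
Poisson algebraic group $G$, namely the double $D=G\times G$ and the dual $G^*$.
The relevant earlier results are the following.

\begin{itemize}
\item[i)] \textit{Enveloping algebras}: Gelfand and Kirillov \cite{GK} conjectured
that the enveloping algebra of an algebraic Lie algebra is birationally a Weyl
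algebra over a purely transcendental field, and proved it for $\mathfrak{sl}_n$.
Premet \cite{P} disproved it for the simple Lie algebras of the types listed in
the abstract. He reduced modulo $p$ and applied a theorem of
Colliot-Th\'el\`ene, Kunyavski\u{\i}, Popov and Reichstein \cite{CKPR}, which says
that in these types $\C(\fg)$ and $\C(G)$ are not rational over their fields of
adjoint invariants.

\item[ii)] \textit{Cluster structures}: Gekhtman, Shapiro and Vainshtein
\cite{GSV1} conjectured that each Belavin--Drinfeld structure on $G$ is compatible
with a cluster structure. Their programme has since been enlarged to include
generalized cluster structures, doubles and duals. For the double and for the
push-forward of the dual bracket to $G$, such structures were constructed in type
$A$ in \cite{GSV2,V,GV}. In general type, the functions on the standard dual group
are known to be the Weyl group invariants of a cluster Poisson algebra \cite{S}.

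\item[iii)] \textit{Quantum groups}: the quantum Gelfand--Kirillov conjecture is
known for quantized nilpotent and Borel subalgebras \cite{AD,J,C}, and for the
full quantized enveloping algebra in type $A$ \cite{FM,FH}.
\end{itemize}

We show that the positive results in type $A$ cannot be extended to any $G$
satisfying the condition
\begin{equation}\label{type}\tag{$*$}
\text{the Dynkin diagram of $G$ contains a subdiagram of type $B_3$ or $D_4$.}
\end{equation}
These are the simple groups not of type $A_n$, $C_n$ or $G_2$. Our main result,
Theorem \ref{main}, says that for every Belavin--Drinfeld structure on such a
group, the function fields of $D$ and $G^*$ are not stably rational over their
Casimir fields. This excludes log-canonical coordinates, Darboux coordinates and
every mixture of the two. Theorem \ref{quantum} says that $\Frac U_q(\fg)$ is not
the division ring of a quantum torus. To our knowledge both statements are new.
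The method does not decide types $C_n$ and $G_2$, nor the conjecture of
\cite{GSV1} for the simple group $G$ itself.

The obstruction is a cohomology class of the weight lattice of the kind used in
\cite{CK,CKPR}, and we construct it from scratch. The theorem of \cite{CKPR} does
not apply directly to our groups. Indeed, $G^*$ is a finite cover of an open
subset of $G$, and irrationality can disappear on a cover. The double has
additional Casimirs, which depend on the Belavin--Drinfeld data. We deal with both
difficulties at once by expanding functions along a generic arc through the
identity, where the dressing action becomes the adjoint action. The same arc
handles the further finite cover that occurs at a root of unity. The passage to
roots of unity is modelled on Premet's reduction modulo $p$.

Section \ref{sec:lattice} constructs the class and turns it into a criterion for
irrationality. Section \ref{sec:poisson} introduces Poisson fields of
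Gelfand--Kirillov type and describes doubles and duals near the identity. The main
theorem is proved in section \ref{sec:main}, and its quantum counterpart in
section \ref{sec:quantum}. Section \ref{sec:final} lists the cases left undecided.

\subsection{Notation and conventions}

All fields contain $\C$. A field extension $K/k$ is \textbf{rational} if it is
finitely generated and purely transcendental. It is \textbf{stably rational} if
$K(z_1,\dots,z_p)/k$ is rational for some indeterminates $z_i$. The field of
Casimirs of a Poisson field $K$ is denoted by $\Cas(K)$.

Throughout, $G$ is a connected complex simple algebraic group of rank $r$, of any
isogeny type. We fix a maximal torus $T$, with Lie algebra $\ft\subseteq\fg$ and
Weyl group $W$. The weight lattice of the root system is $P$, and
$P_\Q=P\otimes\Q$. We set $F=G/T$. This variety does not depend on the isogeny
type, and $W$ acts on it by $xT\mapsto xn^{-1}T$, with $n$ in the normalizer of
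$T$. For $\xi\in\fg$, the vector field on $G$ generating conjugation by $\xi$ is
written $\xi_G$.

\section{Weight lattices and divisors on $G/T$}\label{sec:lattice}

\subsection{Locally trivial classes}

Let $H$ be a finite group. A \textbf{permutation module} is a free abelian group,
possibly of infinite rank, with a basis permuted by $H$. A cohomology class of $H$
is \textbf{locally trivial} if it restricts to zero on every cyclic subgroup. The
next lemma is standard.

\begin{lemma}\label{perm}
If $\Pi$ is a permutation module, then $H^1(H,\Pi)=0$, and every locally trivial
class in $H^2(H,\Pi)$ is zero.
\end{lemma}

\begin{proof}
Cohomology of a finite group commutes with direct sums, so we may assume that
$\Pi=\Z[H/H']$. By Shapiro's lemma, restriction to $H'$ followed by projection onto
the trivial coset is an isomorphism $H^i(H,\Pi)\rmap H^i(H',\Z)$. It preserves
local triviality. Now $H^1(H',\Z)=0$ and $H^2(H',\Z)=\mathrm{Hom}(H',\Q/\Z)$, and a
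homomorphism vanishing on all cyclic subgroups is zero.
\end{proof}

The use of Klein four-subgroups of $W$ in the following statement comes from
\cite{CK,CKPR}.

\begin{lemma}\label{class}
Assume \eqref{type}. There exist a subgroup $H\subseteq W$ and a nonzero locally
trivial class $a\in H^1(H,P)$.
\end{lemma}

\begin{proof}
It is enough to find $H$ and $v\in P_\Q$ such that each element of $H$ fixes a
point of $v+P$, while $H$ itself does not. Indeed, $h\mapsto hv-v$ is then a
cocycle with values in $P$. It is a coboundary on a subgroup exactly when that
subgroup fixes a point of $v+P$.

Suppose first that the type is $B_3$ or $D_4$, so that
$P=\Z^r\cup(\Z+\frac12)^r$. Write vectors as $(x,y,z)$ with $z\in\Q^{r-2}$, and put
$\mathbf 1=(1,\dots,1)\in\Q^{r-2}$. Let $H$ consist of the identity and the maps
\begin{align*}
h_1(x,y,z)&=(-x,-y,z),\\
h_2(x,y,z)&=(y,x,-z),\\
h_3(x,y,z)&=(-y,-x,-z).
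\end{align*}
These are signed permutations, with an even number of sign changes when $r=4$, so
$H\subseteq W$. The three vectors
$$v=(0,0,\tfrac12\mathbf 1),\qquad (\tfrac12,\tfrac12,0),\qquad
(\tfrac12,-\tfrac12,0)$$
are congruent modulo $P$, and they are fixed by $h_1,h_2,h_3$, respectively. The
only vector fixed by $H$ is $0$, which is not in $v+P$.

In general, choose a subdiagram of type $B_3$ or $D_4$, with Weyl group
$W'\subseteq W$ and weight lattice $P'$. The orthogonal projection
$P_\Q\rmap P'_\Q$ sends each fundamental weight to a fundamental weight or to zero,
and so maps $P$ onto $P'$. Since $W'$ acts trivially on the kernel, an element of
$W'$ fixes a vector if and only if it fixes its projection. Thus the pair $(H,v)$
found for $P'$ also works for $P$.
\end{proof}

\subsection{Divisors on $G/T$}

Let $L$ be a field on which $W$ acts by $\C$-automorphisms. We let $W$ act on the
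$L$-variety $F_L$ through its actions on both $F$ and $L$.

\begin{lemma}\label{divisors}
There is an exact sequence of $W$-modules
\begin{equation}\label{pic}
1\rmap L(F)^\times/L^\times\rmap\Div(F_L)\rmap P\rmap 0,
\end{equation}
compatible with the inclusion $\C\subseteq L$. For every subgroup $H\subseteq W$,
the connecting map
$$\delta_L:H^1(H,P)\rmap H^2(H,L(F)^\times/L^\times)$$
is injective.
\end{lemma}

\begin{proof}
We may take $G$ simply connected. Then $P$ is the character group of $T$, and
$L[G]$ is factorial with unit group $L^\times$. A divisor on $F_L$ therefore pulls
back to the divisor of a function $f\in L(G)^\times$, unique up to $L^\times$. This
divisor is invariant under right translation by $T$, so $f(xt)=\lambda(t)f(x)$ for
some $\lambda\in P$. We obtain a $W$-equivariant map $\Div(F_L)\rmap P$, whose
kernel consists of the principal divisors. It is surjective because every
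character of $T$ occurs in $\C[G]$. This proves \eqref{pic}. The module
$\Div(F_L)$ is a permutation module, so $\delta_L$ is injective by Lemma
\ref{perm}.
\end{proof}

\subsection{A criterion for irrationality}

With $L$ as above, consider the fields of Laurent series
$$\Lambda_0=L((s))\subseteq\Lambda=L(F)((s)).$$
The group $W$ acts on them coefficientwise. The Lie algebra $\fg$ also acts
coefficientwise on $\Lambda$, by the derivations coming from the left action of
$G$ on $F$. That action is transitive, so $\Lambda_0$ is the common kernel of these
derivations. In particular, $\Lambda_0$ is algebraically closed in $\Lambda$.

\begin{proposition}\label{criterion}
Assume \eqref{type}. Let $N\subseteq M\subseteq\Lambda$ be $W$-stable subfields such
that
\begin{enumerate}
\item $N\subseteq\Lambda_0$, and $W$ acts faithfully on $N$;
\item $M$ contains $\C(F)$, viewed as a field of constant series.
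\end{enumerate}
Then $M^W$ is not stably rational over $N^W$.
\end{proposition}

\begin{proof}
Suppose that $M^W(z)=N^W(y)$, where $z$ is a finite set of indeterminates and $y$
is algebraically independent over $N^W$. Let $W$ act on $M(z)$ fixing $z$. Then it
also fixes $y$. As $W$ acts faithfully on $N$, Galois theory gives $M=N\cdot M^W$.
Hence $M(z)=N(y)$, and $y$ is algebraically independent over $N$. It follows that
$$\Pi:=M(z)^\times/N^\times$$
is a permutation module, with basis the height one primes of $N[y]$.

Consider the $W$-equivariant homomorphisms
$$\C(F)^\times/\C^\times\rmap\Pi\rmap M^\times/N^\times\rmap L(F)^\times/L^\times .$$
The first is induced by the inclusion (2). The second takes the leading
coefficient in $z$ for the lexicographic order. The third takes the first nonzero
coefficient of a Laurent series, and it is well defined by (1). The composition is
the map induced by $\C(F)\subseteq L(F)$.

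Let $H$ and $a$ be as in Lemma \ref{class}. The class $\delta_\C(a)$ is locally
trivial, so its image in $H^2(H,\Pi)$ vanishes by Lemma \ref{perm}. Therefore its
image $\delta_L(a)$ in $H^2(H,L(F)^\times/L^\times)$ vanishes as well. This
contradicts Lemma \ref{divisors}.
\end{proof}

\section{Poisson fields and Poisson groups}\label{sec:poisson}

\subsection{Fields of Gelfand--Kirillov type}

We work with a class of brackets that contains the usual versions of the problem.

\begin{definition}\label{gktype}
A Poisson field $K$ is of \textbf{Gelfand--Kirillov type} if $K=k'(x_1,\dots,x_n)$,
where $k'\subseteq\Cas(K)$ is a subfield, the $x_i$ are algebraically independent
over $k'$, and
$$\{x_i,x_j\}=c_{ij}\,x_i^{\epsilon_i}x_j^{\epsilon_j}$$
for some $c_{ij}\in k'$ and $\epsilon_i\in\{0,1\}$.
\end{definition}

\begin{example}
Birational Darboux coordinates are of this form, with all $\epsilon_i=0$. So are
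log-canonical birational coordinates, with all $\epsilon_i=1$.
\end{example}

\begin{example}\label{cluster}
By a \textbf{compatible cluster structure} on a Poisson variety $Y$ we mean one
whose ambient field is $\C(Y)$ and whose extended clusters are log-canonical. It
may be ordinary or generalized, as in \cite{GSV1,GSV2}. Any extended cluster of
such a structure shows that $\C(Y)$ is of Gelfand--Kirillov type.
\end{example}

\begin{proposition}\label{gkrational}
A Poisson field $K$ of Gelfand--Kirillov type is rational over $\Cas(K)$.
\end{proposition}

\begin{proof}
Regard $K$ as the function field of the $k'$-group $A$ having one factor
$\mathbb G_a$ for each $\epsilon_i=0$ and one factor $\mathbb G_m$ for each
$\epsilon_i=1$. The derivations $\partial_i=x_i^{\epsilon_i}\partial/\partial x_i$
form a basis of its Lie algebra. A function is a Casimir if and only if it is
killed by all the elements $\sum_jc_{ij}\partial_j$. Let $B\subseteq A$ be the
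smallest closed $k'$-subgroup whose Lie algebra contains these elements. It is
connected. In characteristic zero, the Lie algebra of the stabilizer of a rational
function consists of the invariant derivations that kill it. Hence
$\Cas(K)=k'(A/B)$. Finally, $B$ is the product of a vector subgroup and a split
subtorus, so $A\cong B\times A/B$ and $B$ is a rational variety.
\end{proof}

\subsection{Doubles and duals}\label{doubles}

We recall the standard constructions; see e.g. \cite{CP,STS}. Equip
$\fd=\fg\oplus\fg$ with the pairing
$\langle(x,y),(x',y')\rangle=(x,x')-(y,y')$, where $(\cdot,\cdot)$ is a nonzero
invariant form on $\fg$. We identify $\fg$ with the diagonal of $\fd$. A
\textbf{Belavin--Drinfeld structure} on $G$, that is, a factorizable Lie bialgebra
structure on $\fg$, amounts to a Lagrangian subalgebra $\fl\subseteq\fd$ such that
$\fd=\fg\oplus\fl$ as vector spaces. We will not need the classification of these
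subalgebras.

Let $p_1:\fd\rmap\fg$ and $p_2:\fd\rmap\fl$ be the projections. The skew-symmetric
operator
$$R^\sharp=p_1-\tfrac12=\tfrac12-p_2$$
defines an element $R\in\wedge^2\fd$. Three Poisson varieties are associated to
$\fl$.

\begin{example}
The \textbf{Drinfeld double} is the group $D=G\times G$, with the multiplicative
Poisson structure $\pi_D(d)=d\cdot R-R\cdot d$. Here the dots denote left and right
translation.
\end{example}

\begin{example}
An \textbf{algebraic dual group} is a connected algebraic group $G^*$ with a
homomorphism $j:G^*\rmap D$ whose derivative is an isomorphism onto $\fl$. It
carries the unique Poisson structure making $j$ a Poisson map. For the standard
Belavin--Drinfeld structure one can take
\begin{equation}\label{standarddual}
G^*=\{(n_+t,\,n_-t^{-1})\mid n_\pm\in N_\pm,\ t\in T\}\subseteq D,
\end{equation}
where $N_\pm$ are opposite maximal unipotent subgroups normalized by $T$.
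\end{example}

\begin{example}
The map
$$\mu_D:D\rmap G,\qquad (g_1,g_2)\mapsto g_1g_2^{-1},$$
is the quotient by right translations of the diagonal subgroup. It pushes $\pi_D$
forward to the \textbf{Semenov-Tian-Shansky structure} on $G$. We denote the
resulting Poisson variety by $G^\dagger$.
\end{example}

The feature that these three varieties have in common is the following.

\begin{definition}\label{adapted}
Let $Y$ be a smooth irreducible Poisson variety. A morphism $\mu:Y\rmap G$ is
\textbf{adapted} if
\begin{enumerate}
\item $\mu^*f$ is a Casimir for every class function $f\in\C[G]^G$;
\item there are a point $y_0\in\mu^{-1}(e)$ and a holomorphic germ
$\nu:(Y,y_0)\rmap(\C^m,0)$ such that $(\mu,\nu)$ is a local biholomorphism at $y_0$,
and in this chart the vector fields $(\xi_G,0)$, $\xi\in\fg$, are tangent to the
symplectic leaves.
\end{enumerate}
\end{definition}

\begin{proposition}\label{examplesadapted}
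For every Belavin--Drinfeld structure, the maps
$$\mu_D:D\rmap G,\qquad \mu_D\circ j:G^*\rmap G,\qquad
\mathrm{id}:G^\dagger\rmap G$$
are adapted.
\end{proposition}

\begin{proof}
Given $d\in D$ and $u\in\fd$, let $\alpha_u\in T^*_dD$ be defined by
$\alpha_u(d\cdot v)=\langle u,v\rangle$. Then
$\alpha_u(v\cdot d)=\langle\Ad_du,v\rangle$. Since $d\cdot u=(\Ad_du)\cdot d$, the
two expressions for $R^\sharp$ give
\begin{align}
\pi_D^\sharp(\alpha_u)&=d\cdot p_1u-(p_1\Ad_du)\cdot d\label{first}\\
&=(p_2\Ad_du)\cdot d-d\cdot p_2u.\label{second}
\end{align}
For $\xi\in\fg$, the derivative of $\mu_D$ sends $d\cdot\xi$ to $0$ and $\xi\cdot d$
to $\xi_G$. Thus \eqref{first} shows that $\mu_D$ maps all Hamiltonian directions
to directions tangent to conjugacy classes. This is condition (1) for $D$, and it
implies condition (1) for $G^*$ and $G^\dagger$.

For condition (2), take $\xi\in\fg$ and $u=\Ad_d^{-1}\xi$. By \eqref{first} and
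\eqref{second}, the dressing vector field $X_\xi(d):=-\pi_D^\sharp(\alpha_u)$
satisfies
\begin{equation}\label{dressing}
X_\xi(d)=\xi\cdot d-d\cdot p_1u=d\cdot p_2u.
\end{equation}
Let $\nu$ be a germ of submersion at $e\in D$ whose fibers integrate the involutive
distribution $d\cdot\fl$. Since $\fd=\fg\oplus\fl$, the map $(\mu_D,\nu)$ is a local
biholomorphism. By \eqref{dressing} it sends $X_\xi$ to $(\xi_G,0)$. This settles
the double.

By \eqref{second}, the symplectic leaves of $D$ through points of $j(G^*)$ are
tangent to $j(G^*)$. So the $X_\xi$ induce vector fields on $G^*$ tangent to its
leaves. The map $\mu_D\circ j$ is a local biholomorphism at the identity, and it
sends these vector fields to the $\xi_G$. Hence (2) holds for $G^*$ with $m=0$.

Finally, the covectors pulled back by $\mu_D$ are the $\alpha_u$ with $u\in\fg$. By
\eqref{first}, the leaf of $G^\dagger$ at $\mu_D(d)$ has tangent space
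$\{(p_1\Ad_du)_G\mid u\in\fg\}$. The operator $p_1\Ad_d:\fg\rmap\fg$ is invertible
for $d$ near $e$, so (2) holds for $G^\dagger$ with $m=0$.
\end{proof}

\section{The obstruction at the identity}\label{sec:main}

\subsection{Expansion along a generic arc}\label{arc}

Let $\mu:Y\rmap G$ be adapted, and put $K=\C(Y)$. The map $\mu$ is dominant, being
a submersion at $y_0$. We apply the constructions of section \ref{sec:lattice} to
$$L=\C(\ft\times\C^m),$$
with $W$ acting on the factor $\ft$. Points of $F\times\ft\times\C^m$ are written
$(xT,h,u)$.

Using the chart $(\mu,\nu)$, regard a holomorphic germ $f$ at $y_0$ as a germ on
$G\times\C^m$. Define $\iota(f)\in\Lambda$ to be the Taylor series in $s$ of
\begin{equation}\label{iota}
f\bigl(x\exp(sh)x^{-1},\,su\bigr).
\end{equation}
Its coefficients are the homogeneous Taylor components of $f(\exp X,u)$, evaluated
at $X=\Ad_xh$. The map $F\times\ft\rmap\fg$, $(xT,h)\mapsto\Ad_xh$, is dominant and
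$W$-invariant. Therefore $\iota$ is injective and extends to meromorphic germs. In
particular it defines a field embedding
$$\iota:K\rmap\Lambda^W.$$

The series $e^{s\lambda(h)}$, for distinct characters $\lambda$ of $T$, are linearly
independent over $\C(F)$. So the substitution $t=\exp(sh)$ defines a
$W$-equivariant field embedding
$$\kappa:\C(F\times T)\rmap\Lambda.$$
It is the identity on $\C(F)$, and it maps $\C(T)$ into $\Lambda_0$.

\begin{lemma}\label{arclemma}
The embeddings $\iota$ and $\kappa$ have the following properties:
\begin{itemize}
\item[i)] $\iota(\Cas K)\subseteq\Lambda_0$;
\item[ii)] $\iota(\mu^*f)=\kappa(f|_T)$ for $f\in\C[G]^G$, and hence
$\kappa(\C(T)^W)\subseteq\iota(\Cas K)$;
\item[iii)] the compositum $\iota(K)\cdot\kappa(\C(T))$ contains $\C(F)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{iota}, the map $\iota$ intertwines the vector fields $(\xi_G,0)$ with the
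action of $\fg$ on $\Lambda$. These vector fields are tangent to the leaves, so
they kill every Casimir. This gives i).

Let $c:F\times T\rmap G$ be the map $c(xT,t)=xtx^{-1}$. By construction,
$\iota\circ\mu^*=\kappa\circ c^*$. This implies ii), because restriction identifies
$\C[G]^G$ with $\C[T]^W$.

A general element of $T$ has centralizer $T$. Hence the map
$(xT,t)\mapsto(xtx^{-1},t)$ is generically injective, and thus birational onto its
image. So $\C(F\times T)$ is generated by $c^*\C(G)$ and $\C(T)$. Applying $\kappa$
gives iii).
\end{proof}

\begin{theorem}\label{general}
Assume \eqref{type}. If a smooth irreducible Poisson variety $Y$ admits an adapted
map to $G$, then $\C(Y)$ is not stably rational over its field of Casimirs.
\end{theorem}

\begin{proof}
Put $k=\Cas(K)$, and consider the $W$-stable subfields
$$N=\iota(k)\cdot\kappa(\C(T))\subseteq M=\iota(K)\cdot\kappa(\C(T))$$
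of $\Lambda$. The group $W$ acts faithfully on both, and it fixes $\iota(K)$. By
part ii) of Lemma \ref{arclemma}, the degrees $[N:\iota(k)]$ and $[M:\iota(K)]$ are
at most $|W|$. It follows that $N^W=\iota(k)$ and $M^W=\iota(K)$. Parts i) and iii)
give the remaining hypotheses of Proposition \ref{criterion}, which yields the
result.
\end{proof}

\subsection{Doubles and duals revisited}

We can now state the main result.

\begin{theorem}\label{main}
Let $G$ be of type $B_n$ $(n\geq3)$, $D_n$ $(n\geq4)$, $E_6$, $E_7$, $E_8$ or $F_4$,
with any Belavin--Drinfeld structure. Let $Y$ be the Drinfeld double, an algebraic
dual group, or $G^\dagger$. Then $\C(Y)$ is not stably rational over its field of
Casimirs, and it is not of Gelfand--Kirillov type. The same holds for
$\C(Y\times Y')$, where $Y'$ is any smooth irreducible Poisson variety.
\end{theorem}

\begin{proof}
By Proposition \ref{examplesadapted}, $Y$ has an adapted map to $G$. Its
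composition with the projection $Y\times Y'\rmap Y$ is again adapted, as one sees
by adding local coordinates of $Y'$ to $\nu$. Now apply Theorem \ref{general} and
Proposition \ref{gkrational}.
\end{proof}

In view of Example \ref{cluster}, we obtain the following consequence.

\begin{corollary}
None of the Poisson varieties in Theorem \ref{main} admits a compatible cluster
structure, ordinary or generalized.
\end{corollary}

\begin{remark}
For $Y=G^\dagger$ the Casimir field is $\C(G)^G$, so the irrationality statement in
that case is the one proved in \cite{CKPR}. The case $Y=D$ shows that a
quasitriangular Poisson structure on a \emph{semisimple} group, for instance on
$\mathrm{Spin}_7\times\mathrm{Spin}_7$, need not have log-canonical birational
coordinates.
\end{remark}

\section{Quantized enveloping algebras}\label{sec:quantum}

\subsection{The center at a root of unity}

In this section $G$ is simply connected, $G^*$ is the standard dual group
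\eqref{standarddual}, and $\mu:G^*\rmap G$ is the restriction of $\mu_D$. Let
$U_q(\fg)$ be the simply connected quantized enveloping algebra over $\C(q)$,
generated by $E_i$, $F_i$ and $K_\lambda$, $\lambda\in P$. It is a Noetherian domain.

We use the following results of De Concini, Kac and Procesi \cite{DK,DKP}; see
also \cite{DP}. Let $A$ be the ring obtained from $\C[q]$ by inverting a suitable
finite set of nonzero elements. The algebra $U_q(\fg)$ has an $A$-form $\cU$, which
is finitely generated as an algebra and free as a module. There are central
elements $z_1,\dots,z_r\in\cU$ with the following property. If $\ell$ is a
sufficiently large prime and $\zeta$ is a primitive $\ell$-th root of unity, then:
\begin{enumerate}
\item[(Q1)] $\cU_\zeta=\cU/(q-\zeta)\cU$ is a domain, and it is free of rank
$\ell^{\dim\fg}$ over a central subalgebra $Z_0\cong\C[G^*]$;
\item[(Q2)] the images of the $z_i$ generate a subalgebra $Z_1\cong\C[T]^W$;
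\item[(Q3)] the center of $\cU_\zeta$ is $Z_0\otimes_{\C[G]^G}Z_1$, where a class
function $f$ is mapped to $\mu^*f\in Z_0$ and to the function
$t\mapsto f(t^\ell)$ in $Z_1$.
\end{enumerate}

Denote by $K_\ell$ the center of $\Frac\cU_\zeta$, and put $k_\ell=\Frac Z_1$. By
(Q3),
\begin{equation}\label{center}
K_\ell=\C(G^*)\otimes_{\C(G)^G}k_\ell .
\end{equation}
This field has degree $\ell^r$ over $\C(G^*)$. So, by (Q1),
\begin{equation}\label{degree}
\mathrm{trdeg}_\C K_\ell=\dim\fg,\qquad
[\Frac\cU_\zeta:K_\ell]=\ell^{\dim\fg-r}.
\end{equation}

\begin{proposition}\label{rootofunity}
Assume \eqref{type}. Let $k_\ell\subseteq k'\subseteq K_\ell$ be an intermediate
field which is algebraic over $k_\ell$. Then $K_\ell$ is not stably rational over
$k'$.
\end{proposition}

\begin{proof}
Let $\iota$ and $\kappa$ be the embeddings of subsection \ref{arc} for $Y=G^*$. Let
$\kappa_\ell:\C(T)\rmap\Lambda_0$ be given by the substitution $t=\exp(sh/\ell)$. It
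is $W$-equivariant, and its image contains $\kappa(\C(T))$. By part ii) of Lemma
\ref{arclemma}, the map $\iota$ on $\C(G^*)$ and the map $\kappa_\ell$ on
$k_\ell=\C(T)^W$ agree on $\C(G)^G$. In view of \eqref{center}, they define a
homomorphism $\iota_\ell:K_\ell\rmap\Lambda^W$. It is injective because $K_\ell$ is a
field. Set
$$N=\iota_\ell(k')\cdot\kappa_\ell(\C(T))\subseteq
M=\iota_\ell(K_\ell)\cdot\kappa_\ell(\C(T)).$$
Counting degrees as in Theorem \ref{general} gives $N^W=\iota_\ell(k')$ and
$M^W=\iota_\ell(K_\ell)$. We have $N\subseteq\Lambda_0$ because $\Lambda_0$ is
algebraically closed in $\Lambda$. We have $\C(F)\subseteq M$ by part iii) of Lemma
\ref{arclemma}. Hence Proposition \ref{criterion} applies.
\end{proof}

\subsection{Specialization of division rings}

The next lemma plays the role of the reduction modulo $p$ in \cite{P}.

\begin{lemma}\label{specialization}
Let $\cU$ and $\cU'$ be finitely generated $A$-algebras which are free $A$-modules
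and Ore domains. Suppose that they have the same division ring of fractions
$\mathcal D$, as $\C(q)$-algebras. Let $\Xi$ be a set of closed points of
$\mathrm{Spec}\,A$ at which $\cU_\zeta$ and $\cU'_\zeta$ are domains, finite over
finitely generated centers. Then, for all but finitely many $\zeta\in\Xi$,
reduction modulo $q-\zeta$ induces an isomorphism
$\Frac\cU'_\zeta\rmap\Frac\cU_\zeta$.
\end{lemma}

\begin{proof}
Since $\cU$ is free over $A$ and $\cU_\zeta$ is a domain, the order of vanishing at
$q=\zeta$ is a discrete valuation on $\cU$. It extends to $\mathcal D$, with
valuation ring $\mathcal O_\zeta$. An element of value zero can be written
$ab^{-1}$ with $a,b\in\cU$ both of value zero, so the residue division ring is
$\Frac\cU_\zeta$. By freeness, a given nonzero element of $\mathcal D$ is a unit of
$\mathcal O_\zeta$ for all but finitely many $\zeta$.

After discarding finitely many $\zeta$, we may therefore assume that
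$\cU'\subseteq\mathcal O_\zeta$. Reduction gives a homomorphism
$$\psi:\cU'_\zeta\rmap\Frac\cU_\zeta .$$
Write the finitely many generators of $\cU$ as fractions of elements of $\cU'$. We
may also assume that the denominators are units of $\mathcal O_\zeta$. Then the
image of $\psi$ generates $\Frac\cU_\zeta$ as a division ring.

Let $Z$ and $Z'$ be the centers of $\cU_\zeta$ and $\cU'_\zeta$. The image of $\psi$
is a domain, finite over the central subring $\psi(Z')$. Inverting the nonzero
elements of $\psi(Z')$ thus produces a division ring, which must be all of
$\Frac\cU_\zeta$. Hence
$$\dim Z=\dim\psi(Z')\leq\dim Z'.$$
Exchanging the roles of $\cU$ and $\cU'$ gives equality, again for all but finitely
many $\zeta$. So $\psi$ is injective on the domain $Z'$. Every nonzero ideal of
$\cU'_\zeta$ meets $Z'$ nontrivially. Therefore $\psi$ is injective, and it extends
to the required isomorphism.
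\end{proof}

\subsection{The quantum Gelfand--Kirillov conjecture}

Given a skew-symmetric integer matrix $(a_{ij})$, the associated \textbf{quantum
torus} is the algebra generated by $x_1^{\pm1},\dots,x_n^{\pm1}$ with relations
$x_ix_j=q^{a_{ij}}x_jx_i$. The matrix may be degenerate, so central indeterminates
are allowed.

\begin{theorem}\label{quantum}
Let $\fg$ be of type $B_n$ $(n\geq3)$, $D_n$ $(n\geq4)$, $E_6$, $E_7$, $E_8$ or $F_4$.
Then $\Frac U_q(\fg)$ is not isomorphic, as a $\C(q)$-algebra, to the division ring
of fractions of a quantum torus.
\end{theorem}

\begin{proof}
Suppose that $\Frac\cU=\Frac\cT$, where $\cT$ is a quantum torus over $A$ with
generators $x_1,\dots,x_n$. After a monomial change of variables, we may assume
that the first $c$ rows and columns of $(a_{ij})$ vanish and that the remaining
block is nondegenerate. The center of $\Frac\cT$ is then $\C(q)(x_1,\dots,x_c)$.
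Hence there are relations
\begin{equation}\label{relations}
z_jQ_j=P_j,\qquad P_j,Q_j\in A[x_1,\dots,x_c],\quad Q_j\neq0.
\end{equation}

Let $\zeta$ be a primitive root of unity of large prime order $\ell$. We may assume
that $\ell$ does not divide the determinant of the nondegenerate block, and that no
$Q_j$ vanishes at $q=\zeta$. By Lemma \ref{specialization}, we may also assume that
reduction identifies $\Frac\cT_\zeta$ with $\Frac\cU_\zeta$. Computing the center in
the quantum torus, we find
$$K_\ell=\C(x_1,\dots,x_c,x_{c+1}^\ell,\dots,x_n^\ell),\qquad
[\Frac\cU_\zeta:K_\ell]=\ell^{\,n-c}.$$
Comparison with \eqref{degree} gives $n=\dim\fg$ and $c=r$.

Put $k'=\C(x_1,\dots,x_r)$. By \eqref{relations} and (Q2), this field contains
$k_\ell$. Both have transcendence degree $r$, so $k'$ is algebraic over $k_\ell$.
But $K_\ell$ is rational over $k'$, which contradicts Proposition
\ref{rootofunity}.
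\end{proof}

\section{Conclusions and final remarks}\label{sec:final}

Theorems \ref{main} and \ref{quantum} answer the Gelfand--Kirillov question for
doubles, duals and simply connected quantized enveloping algebras in every type
other than $A_n$, $C_n$ and $G_2$. The obstruction depends on the Weyl group
occurring as a Galois group over the Casimirs. It is thus consistent with the
cluster description in \cite{S}, which takes place on a $W$-cover.

We have not decided types $C_n$ ($n\geq2$) and $G_2$. In type $C_n$ the field
$\C(G)$ is rational over $\C(G)^G$ by \cite{CKPR}, so a negative answer for
$G^\dagger$ would need an invariant that sees the symplectic form on the generic
leaf. Nor does the argument apply to a Belavin--Drinfeld structure on the simple
group $G$ itself, for which we have no adapted map.

\end{document}
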